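\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}

\title[Stable geodesics and Husimi distributions]{Stable closed geodesics and maximal concentration of Husimi distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the boundary of a Grauert tube of an $(n+1)$-dimensional manifold, Chang and Rabinowitz bounded the $L^2\to L^q$ norm of the unit spectral projections of the Reeb Toeplitz operator by $C\la^{n(1/2-1/q)}$. We find the optimal constant as the spectral window shrinks, for every $q>2$ and with no hypothesis on the geodesic flow. It is a supremum over the linearly stable closed geodesics, and it vanishes exactly when there are none. Husimi distributions of maximal growth are shown to have the profile of a beam along such a geodesic. The same condition characterizes the smooth metrics for which Sogge's estimates below the critical exponent are sharp on shrinking windows. For exact eigenfunctions the condition is always necessary, is sufficient for generic metrics, and is not sufficient in general.
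\end{abstract}

\maketitle

\section{Statement of main results}

This article determines when the mapping estimates of Chang and Rabinowitz \cite{CR} stay sharp on shrinking spectral windows, and finds the best constant in the $L^2\to L^q$ estimate (Theorem~\ref{main}). The main step is a description of all parabolic scaling limits of quasimodes along the geodesic flow (Proposition~\ref{limit}). We then apply it to Laplace eigenfunctions, in the complex and in the real domain.

Let $(M,g)$ be a closed real analytic Riemannian manifold of dimension $m=n+1\ge2$, and let $X=\partial M_\tau$ be the boundary of a Grauert tube. We identify $X$ with $S^*M$, so that the contact form is $\alpha=\xi\,dx$ and its Reeb field $\Xi$ generates the unit speed geodesic flow $G^t$. Put $D=-i\Xi$ and $d\mu=\alpha\wedge(d\alpha)^n/n!$. Let $\Pi$ be the Szeg\H{o} projector of $L^2(X,d\mu)$ onto the Hardy space $\cH$. Up to normalization, the operator studied in \cite{CR} is $A=\Pi D\Pi$.

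The applications need a wider setting, in which we prove Theorem~\ref{main} and Corollary~\ref{pq}. There $X^{2n+1}$ is the boundary of any smoothly bounded, relatively compact, strictly pseudoconvex domain in a Stein manifold. The form $\alpha$ is any contact form for its CR structure with positive Levi form. The operator $A$ is any self-adjoint first order Toeplitz operator whose symbol at $r\alpha$ is $r$.

Write $\Pi_I$ for the spectral projections of $A$, extended by zero on $\cH^\perp$, and set
\[
\sigma(q)=n\Big(\frac12-\frac1q\Big).
\]
The estimate of \cite{CR} reads $\|\Pi_{[\la,\la+1]}\|_{L^2\to L^q}\le C\la^{\sigma(q)}$. Its exponent is sharp on every $M$.

Let $\gamma$ be a closed orbit of $G^t$ through $x$, with primitive period $L$ and linear Poincar\'e map $S=dG^L|_V$, where $V=\ker\alpha_x$. We call $\gamma$ \emph{stable} if $\sup_{j\in\Z}\|S^j\|<\infty$. For a closed geodesic this means that all normal Jacobi fields are bounded. Resonances, and even $S=I$, are allowed.

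Along $\gamma$ there are Bargmann--Fock spaces $\cF_t\subset L^2(V)$ and unitary maps $U_t\colon\cF_0\to\cF_t$. Their monodromy $\cM$ is a metaplectic quantization of $S$; see Section~\ref{fock}. A \emph{Floquet beam} is a function $F(t,z)=(U_tf)(z)$, where $f$ is an eigenvector of $\cM$. For stable $\gamma$ define
\begin{equation}\label{cq}
c_q(\gamma)=\sup_{F\text{ Floquet beam}}\frac{\|F\|_{L^q([0,L]\times V)}}{\|F\|_{L^2([0,L]\times V)}}>0 .
\end{equation}

\begin{Th}[Optimal constant for shrinking windows]\label{main}
For $2<q\le\infty$,
\[
\lim_{\delta\to0}\ \limsup_{\la\to\infty}\ \la^{-\sigma(q)}\,\|\Pi_{[\la,\la+\delta]}\|_{L^2\to L^q}
=\Lambda_q:=\sup_{\gamma\text{ stable}}c_q(\gamma),
\]
where $\sup\emptyset=0$. In particular, the limit is zero if and only if there is no stable closed orbit. If $\ell$ is the infimum of the periods of the stable closed orbits, then
\begin{equation}\label{univ}
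\Lambda_q\le(2/q)^{n/q}\big((2\pi)^n\ell\big)^{-(\frac12-\frac1q)} .
\end{equation}
\end{Th}

Equality holds in \eqref{univ} for $q=\infty$ on the tubes of the round sphere. It holds for all $q$ when $G^t$ preserves the CR structure.

\begin{Cor}[Smooth windows and other exponents]\label{pq}
\leavevmode
\begin{enumerate}
\item[(a)] Let $\chi$ be a Schwartz function. If $\Pi_{[\la,\la+\delta]}$ is replaced by $\chi((A-\la)/\delta)\Pi$ in Theorem~\ref{main}, the limit becomes $\|\chi\|_\infty\Lambda_q$.
\item[(b)] Let $1\le p\le2\le q\le\infty$ and $p<q$. Then
\[
\lim_{\delta\to0}\limsup_{\la\to\infty}\la^{-n(\frac1p-\frac1q)}\|\Pi_{[\la,\la+\delta]}\|_{L^p\to L^q}=0
\]
if and only if there is no stable closed orbit.
\end{enumerate}
\end{Cor}

We turn to Laplace eigenfunctions $-\Delta\vp=\la^2\vp$, always with $\|\vp\|_{L^2(M)}=1$. Let $\tilde\vp=\vp^\C/\|\vp^\C\|_{L^2(X)}$ be the normalized analytic continuation, so that $|\tilde\vp|^2$ is the Husimi distribution. Here $\tau$ is small enough for the facts in Section~\ref{poisson} to hold. We call a closed geodesic \emph{nonresonant} if the eigenvalues of $S$ are $e^{\pm i\theta_j}$ with $\theta_1,\dots,\theta_n,\pi$ rationally independent.

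\begin{Th}[Husimi distributions of maximal growth]\label{husimi}
Let $\vp_k$ be eigenfunctions with $\la_k\to\infty$. If $\|\tilde\vp_k\|_{L^q}\gtrsim\la_k^{\sigma(q)}$ for one $q>2$, the same holds for all $q\in(2,\infty]$. Whenever $|\tilde\vp_k(x_k)|\gtrsim\la_k^{n/2}$, the following hold along a subsequence.
\begin{enumerate}
\item[(a)] The points $x_k$ converge to a point of a stable closed geodesic $\gamma$, and every weak$^*$ limit of $|\tilde\vp_k|^2d\mu$ gives $\gamma$ positive mass.
\item[(b)] The parabolic rescalings \eqref{rescale} of $\tilde\vp_k$ converge locally uniformly to $h(t)\,\cT_{z_0}U_tf$. Here $h$ is nowhere zero, $\cT_{z_0}$ is a Heisenberg translation, and $f$ is an eigenvector of a power of $\cM$. If $\gamma$ is nonresonant, $U_tf$ is a single Hermite--Gaussian beam.
\end{enumerate}
In particular, if there is no stable closed geodesic, then $\|\tilde\vp\|_{L^q}=o(\la^{\sigma(q)})$ for all $q>2$.
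\end{Th}

The next theorem concerns $M$ itself and does not require analyticity. For $2<p<p_c:=\frac{2(m+1)}{m-1}$, Sogge's estimate \cite{Sogge} is $\|\mathbf 1_{[\la,\la+1]}(\sqrt{-\Delta})\|_{L^2\to L^p}\le C\la^{\sigma(p)/2}$.

\begin{Th}[The real domain]\label{real}
Let $(M,g)$ be a closed smooth Riemannian manifold and $2<p<p_c$. Then
\[
\lim_{\delta\to0}\limsup_{\la\to\infty}\la^{-\sigma(p)/2}\,\|\mathbf 1_{[\la,\la+\delta]}(\sqrt{-\Delta})\|_{L^2(M)\to L^p(M)}=0
\]
if and only if $(M,g)$ has no stable closed geodesic.
\end{Th}

Say that $g$ has \emph{maximal growth} if some sequence of exact eigenfunctions with $\la_k\to\infty$ satisfies $\|\vp_k\|_{L^p(M)}\gtrsim\la_k^{\sigma(p)/2}$. By Section~\ref{laplace}, this property does not depend on $p\in(2,p_c)$. For analytic $g$ it is equivalent to $\|\tilde\vp_k\|_{L^q(X)}\gtrsim\la_k^{\sigma(q)}$, for any $q>2$. Theorem~\ref{real} shows that maximal growth requires a stable closed geodesic. Our last result concerns the converse.

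\begin{Th}[Exact eigenfunctions]\label{exact}
\leavevmode
\begin{enumerate}
\item[(a)] If an analytic metric $g$ has a nonresonant closed geodesic, there is an analytic function $f$ such that $e^{sf}g$ has maximal growth for a residual set of $s$ near $0$.
\item[(b)] On any closed manifold of dimension at least two, there is a residual set of $C^\infty$ metrics for which maximal growth is equivalent to the existence of a stable closed geodesic.
\item[(c)] There is an analytic metric on the $2$-torus that has a stable closed geodesic but does not have maximal growth.
\end{enumerate}
\end{Th}

\begin{Rem}
We obtain no rate in the little-$o$ statements. We do not treat $p>2$ in Corollary~\ref{pq}(b), nor $p=p_c$ in Theorem~\ref{real}.
\end{Rem}

\subsection{Comparison to prior results}

\subsubsection{Grauert tubes}
The scaling asymptotics and norm estimates of \cite{CR} were refined by Paoletti \cite{Pao} and extended to the equivariant case by Gallivanone and Paoletti \cite{GP}. These works concern windows of fixed width, on which the order of growth is the same for every metric.

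The closest earlier work is that of Zelditch \cite{ZH}. He proves a two-term pointwise Weyl law on $X$ and relates its jumps to the point spectrum of the quantized Poincar\'e map. He concludes that maximal sup norm growth requires an elliptic closed geodesic. The idea that the point spectrum of $\cM$ governs the problem is therefore his. His analysis is made at a fixed point of $X$, and his dynamical criterion for jumps assumes that $S$ is semisimple. He asks which metrics have Husimi distributions of maximal growth, and conjectures that the bound is attained only by Gaussian beams.

Theorem~\ref{main} gives a necessary and sufficient condition with the exact constant, for all $q>2$ and all Poincar\'e maps. It also allows the concentration point to move with $\la$, which is needed to control norms. Theorem~\ref{husimi} confirms the conjecture at the level of scaling limits, with Floquet beams in place of Gaussian ones.

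\subsubsection{The real domain}
Sogge and Zelditch \cite{SZ} asked which manifolds have maximal $L^p$ growth. For $p=\infty$ and analytic metrics, they answered the question for quasimodes in \cite{SZ2}. For small $p$, Toth and Zelditch \cite{TZ} suggested a link with stable elliptic geodesics, and Blair \cite{Blair} records this as an expectation. Nonresonant geodesics carry Gaussian beam quasimodes \cite{BB,Ral}.

In the other direction, Blair and Sogge \cite{BS} reduced the problem to Kakeya--Nikodym averages. Gains with explicit rates are known in nonpositive curvature (see \cite{HS}) and under uniform expansion hypotheses on the linearized flow \cite{Blair}. Theorem~\ref{real} identifies the exact condition for a gain.

\subsubsection{Modes and quasimodes}
Colin de Verdi\`ere \cite{CdV}, adapting an argument of Hassell \cite{Has}, showed that almost every member of a suitable conformal family of surfaces has exact eigenfunctions localized on an elliptic geodesic. Our proof of Theorem~\ref{exact}(a),(b) follows his scheme. The new point is to let the conformal factor vanish to exactly second order and to compare the speeds of eigenvalues and quasi-eigenvalues. This gives localization at the scale $\la^{-1/2}$.

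\subsection{Organization of the paper}
Section~\ref{background} collects background and two lemmas on the linear model. Section~\ref{scaling} identifies the scaling limits. Section~\ref{estimates} proves Theorem~\ref{main} and its corollary, by a profile decomposition in the spirit of \cite{Ger}. Section~\ref{laplace} proves Theorems~\ref{husimi} and~\ref{real}, and Section~\ref{modes} proves Theorem~\ref{exact}.

\section{Background}\label{background}

Norms without a subscript are $L^2$ norms, and $H^s$ denotes a Sobolev space.

\subsection{The Szeg\H{o} projector and Toeplitz operators}
We use two facts from \cite{BSj}; see also \cite{BGr}. First, modulo a smooth kernel,
\[
\Pi(x,y)=\int_0^\infty e^{ir\psi(x,y)}s(x,y,r)\,dr .
\]
Here $s$ is a classical symbol of order $n$ and $\operatorname{Im}\psi\ge c\,d(x,y)^2$. On the diagonal, $\psi=0$ and $d_x\psi=-d_y\psi=\alpha$. A kernel of this form with amplitude of order $n+j$ defines an operator in $\Psi^j_{1/2,1/2}$. Second, there is the subelliptic estimate
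\begin{equation}\label{kohn}
\|(1-\Pi)v\|\le C\big(\|\bar\partial_bv\|_{H^{-1/2}}+\|v\|_{H^{-1}}\big).
\end{equation}

In $\Psi_{1/2,1/2}$, each factor of $x-y$ in the kernel lowers the order by $\frac12$. Thus $[b,\Pi]$ has order $-\frac12$ for $b\in C^\infty(X)$. The kernel of $[\Xi,\Pi]$ is $(\Xi_x+\Xi_y)\Pi(x,y)$. Since the flow preserves $\alpha$, the function $(\Xi_x+\Xi_y)\psi$ vanishes to second order on the diagonal. Hence $[D,\Pi]$ has order zero, and it is bounded on every $H^s$.

By the Toeplitz calculus \cite{BG}, $A=\Pi(D+b)\Pi+A_{-1}$, with $b$ real and $A_{-1}$ a Toeplitz operator of order $-1$. For $u\in\cH$ we get
\begin{equation}\label{DA}
(D+b-\la)u=(A-\la)u+Zu-A_{-1}u,\qquad Z=(1-\Pi)(D+b)\Pi .
\end{equation}
The operator $Z=[D+b,\Pi]\Pi$ has order zero.

A sequence $u_k\in\cH$, with frequencies $\la_k\to\infty$, is \emph{admissible} if
\[
\|u_k\|_{H^j}+\|(D-\la_k)u_k\|_{H^j}\le C_j\la_k^j\qquad\text{for all }j\ge0 .
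\]
By \eqref{DA} and the ellipticity of $A$, every $L^2$-bounded sequence with spectrum in $[\la_k-1,\la_k+1]$ is admissible.

\subsection{The Poisson transform}\label{poisson}
Let $g$ be analytic, and let $\cP$ send each eigenfunction $\vp$ to $e^{-\tau\la}\vp^\C|_X$. We use Boutet de Monvel's theorem in the following form \cite{Bou,Gui,Leb,ZP}. The map $\cP\colon H^s(M)\to\cH\cap H^{s+n/4}(X)$ is an isomorphism, and $\cP^*\cP$ is a positive elliptic pseudodifferential operator of order $-n/2$. The operator
\[
W=\cP(\cP^*\cP)^{-1/2}\colon L^2(M)\to\cH
\]
is unitary. It conjugates classical pseudodifferential operators to Toeplitz operators with the same order and principal symbol, where $T^*M\setminus0$ is identified with $\{r\alpha:r>0\}$. This holds for any smooth densities on $M$ and $X$.

If $g$ is only smooth, we build $X$ and $\cP$ from an auxiliary analytic metric. We identify $X$ with $S^*_gM$ along rays, take $\alpha=\xi\,dx|_{S_g^*M}$, and use the densities $dV_g$ and $d\mu$. In both cases $W\sqrt{-\Delta_g}\,W^*$ is an operator $A$ as in Theorem~\ref{main}, and $G^t$ is the geodesic flow of $g$.

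\subsection{Bargmann--Fock spaces along an orbit}\label{fock}
See \cite{Fol} for the standard facts used here. Fix $x\in X$. Put $V=\ker\alpha_x$, $\omega=d\alpha|_V$ and $dz=\omega^n/n!$. Let $J_t$ be the complex structure on $V$ obtained by pulling back the CR structure at $G^tx$ by $dG^t$. Define
\[
\nabla_w=\partial_w-\tfrac i2\omega(z,w),\qquad
\cF_t=\{f\in L^2(V):\nabla_{v+iJ_tv}f=0\text{ for all }v\in V\}.
\]
The elements of $\cF_t$ are $J_t$-holomorphic multiples of $\Omega_t=e^{-\omega(z,J_tz)/4}$, and they tend to zero at infinity. The Heisenberg translations
\[
(\cT_af)(z)=e^{\frac i2\omega(a,z)}f(z-a)
\]
act irreducibly on each $\cF_t$, and $\cT_a\cT_v\cT_{-a}=e^{i\omega(a,v)}\cT_v$. Carlen's inequality \cite{Car} states that
\begin{equation}\label{carlen}
\|f\|_{L^q}\le(2/q)^{n/q}(2\pi)^{-\sigma(q)}\|f\|\qquad(f\in\cF_t,\ 2\le q\le\infty),
\end{equation}
with equality for $f=\Omega_t$.

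The orthogonal projection $P_t$ onto $\cF_t$ has kernel $(2\pi)^{-n}(\cT_w\Omega_t)(z)$, so it is smooth in $t$ in operator norm. Let $U_t$ solve $\dot U_t=[\dot P_t,P_t]U_t$ with $U_0=1$. It is unitary, commutes with every $\cT_a$, and maps $\cF_0$ onto $\cF_t$. The solutions of
\[
F(t)\in\cF_t,\qquad P_t\,\partial_tF(t)=0
\]
are exactly $F(t)=U_tf$ with $f\in\cF_0$. This is the usual parallel transport of Fock spaces; compare \cite{KW}.

Suppose that $x$ lies on a closed orbit $\gamma$, and put $\cS f=f\circ S$. Since $J_{t+L}=S^{-1}J_tS$, the operator $\cM=\cS^{-1}U_L$ is unitary on $\cF_0$, and
\begin{equation}\label{mono}
U_{t+jL}f=\cS^jU_t\cM^jf,\qquad \cM\cT_v\cM^{-1}=\cT_{Sv}.
\end{equation}
If $\gamma$ is stable, $S$ is symplectically conjugate to a diagonal unitary matrix. Then $\cM$ has an eigenbasis of Hermite functions, so Floquet beams exist. If $\gamma$ is nonresonant, these functions have distinct eigenvalues for every power of $\cM$.

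Inequality \eqref{carlen} gives \eqref{univ}. In the two equality cases listed after Theorem~\ref{main}, $\Omega_0$ is an eigenvector of $\cM$, and its beam attains the bound.

\begin{Lemma}\label{affine}
Suppose that $\cT_a\cM^N$ has an eigenvector $f$, for some $a\in V$ and $N\ge1$. Then $\gamma$ is stable, and $f=\cT_{z_0}f_0$ with $z_0\in V$ and $f_0$ an eigenvector of $\cM^N$.
\end{Lemma}

\begin{proof}
Take $\|f\|=1$ and put $\rho(v)=\langle\cT_vf,f\rangle$. This function is continuous, equals $1$ at the origin, and tends to $0$ at infinity. Conjugating $\cT_v$ by $\cT_a\cM^N$ gives
\[
\rho(v)=e^{i\omega(a,S^Nv)}\rho(S^Nv).
\]
Thus $\{|\rho|\ge\frac12\}$ is a compact neighborhood of $0$ that is invariant under $S^N$. Hence $\gamma$ is stable.

For small $v\in\ker(1-S^N)$ the same identity gives $\omega(a,v)=0$. The symplectic orthogonal of $\ker(1-S^N)$ is the range of $1-S^N$, so $a=(1-S^N)z_0$ for some $z_0$. Then $\cT_a\cM^N$ is a scalar multiple of $\cT_{z_0}\cM^N\cT_{-z_0}$.
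\end{proof}

\begin{Lemma}\label{iterate}
Let $\gamma$ be stable, let $f$ be an eigenvector of $\cM^N$, and put $F(t)=\cT_{z_0}U_tf$. Then
\[
\|F\|_{L^q([0,NL]\times V)}\le c_q(\gamma)\,\|F\|_{L^2([0,NL]\times V)} .
\]
\end{Lemma}

\begin{proof}
We may take $z_0=0$. Write $f=\sum_{j=1}^Nf_j$ orthogonally, with $\cM f_j=\zeta e^{2\pi ij/N}f_j$ and $|\zeta|=1$. Parseval's identity on $\Z/N\Z$ gives, pointwise,
\[
\sum_{l=0}^{N-1}|U_t\cM^lf|^2=N\sum_j|U_tf_j|^2 .
\]
By \eqref{mono}, the inclusion $\ell^2\subset\ell^q$, and Minkowski's inequality,
\[
\|F\|^2_{L^q([0,NL]\times V)}\le N\sum_j\|U_tf_j\|^2_{L^q([0,L]\times V)}\le c_q(\gamma)^2NL\|f\|^2 .\qedhere
\]
\end{proof}

\section{Scaling limits along the Reeb flow}\label{scaling}

\subsection{Heisenberg coordinates along an orbit}
Let $x_k\to x$ and $\la_k\to\infty$. We often write $\la$ for $\la_k$. Take a Darboux chart at $x$, recenter it at $x_k$ by a Heisenberg translation, and extend it by the flow. This gives local diffeomorphisms $\kappa_k\colon\R\times B_r\to X$, where $B_r\subset V$ is a small ball, with
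\[
\kappa_k(0,0)=x_k,\qquad\kappa_k(t,z)=G^t\kappa_k(0,z),\qquad\kappa_k^*\alpha=dt+\tfrac12\omega(z,dz).
\]
They converge in $C^\infty_{\rm loc}$ to such a map at $x$, whose differential at the origin is the identity on $V$. We have $\kappa_k^*d\mu=dt\,dz$. Define
\begin{equation}\label{rescale}
(\cR_ku)(t,z)=\la^{-n/2}e^{-i\la t}\,u\big(\kappa_k(t,z/\sqrt\la)\big)\,\mathbf 1_{\{|z|<r\sqrt\la\}} .
\end{equation}

The maps $\kappa_k$ are injective on time intervals of a fixed small length. So $\cR_k\colon L^2(X)\to L^2(I\times V)$ is uniformly bounded for each bounded interval $I$. If $\Psi\in L^2(\R\times V)$ has bounded support in $t$, then $\cR_k^*\Psi$ is the sum of $\la^{n/2}e^{i\la t}\Psi(t,\sqrt\la z)$ over the preimages $(t,z)$ of a point. It is bounded in $L^2$ and tends weakly to zero. With $D_t=-i\partial_t$,
\begin{equation}\label{intertwine}
\cR_k(D-\la)=D_t\cR_k,\qquad(D-\la)\cR_k^*=\cR_k^*D_t .
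\end{equation}

The horizontal lift of $v\in V$ is $\partial_v-\frac12\omega(z,v)\partial_t$. Let $J^k(t,z)$ be the CR structure in this frame, so that $J^k(t,0)\to J_t$. On $|z|<r\sqrt\la$, the components of $\la^{-1/2}\bar\partial_bu$ rescale to
\begin{equation}\label{CR}
\Big(\nabla_w-\frac{\omega(z,w)}{2\la}\,\partial_t\Big)\cR_ku,\qquad w=v+iJ^k(t,z/\sqrt\la)v,\quad v\in V.
\end{equation}

\begin{Lemma}[Compactness]\label{compact}
Let $u_k$ be admissible. A subsequence of $F_k=\cR_ku_k$ converges locally uniformly to a function $F\in H^1_{\rm loc}(\R;L^2(V))$ with $F(t)\in\cF_t$. Moreover, for every smooth vector field $Y$,
\begin{equation}\label{pointwise}
\|u_k\|_{L^\infty}\le C\la^{n/2},\qquad\|Yu_k-i\la\,\alpha(Y)u_k\|_{L^\infty}\le C_Y\la^{(n+1)/2}.
\end{equation}
\end{Lemma}

\begin{proof}
Put $F^{j,e}=(\la^{-1}\partial_t)^j\partial_t^eF_k$ for $j\ge0$ and $e\in\{0,1\}$. By admissibility and \eqref{intertwine}, these are bounded in $L^2(I\times V)$.

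The expressions \eqref{CR} vanish. For fixed $t$, the operators $\partial_w$ form an overdetermined elliptic system in $z$, uniformly in $k$. Differentiating \eqref{CR} expresses $\partial_wF^{j,e}$ through two kinds of terms, with coefficients bounded in $C^\infty_{\rm loc}$. The first are functions $F^{j',e'}$. The second are first $z$-derivatives of $F^{j',e'}$ with $j'+e'<j+e$. Apply the interior elliptic estimate in $z$ and integrate in $t$. Induction on $s$, and for fixed $s$ on $j+e$, bounds every $F^{j,e}$ locally in $L^2_tH^s_z$.

Now use $\sup_t\|G(t)\|^2\le C\|G\|(\|G\|+\|\partial_tG\|)$ and Sobolev embedding in $z$. On compact sets, all $z$-derivatives of $F_k$ are uniformly bounded and uniformly $\frac12$-H\"older in $t$, and $|\partial_tF_k|\le C\sqrt\la$. The Arzel\`a--Ascoli theorem gives the limit $F$, and \eqref{CR} gives $F(t)\in\cF_t$.

Evaluating these bounds at the origin gives \eqref{pointwise} at $x_k$. The convergent sequence $x_k$ was arbitrary, so \eqref{pointwise} follows.
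\end{proof}

\begin{Lemma}[The rescaled Szeg\H{o} projector]\label{szego}
Let $\Psi\in L^2(\R\times V)$ have bounded support in $t$, and put $(P\Psi)(t)=P_t\Psi(t)$. Then $\|\Pi\cR_k^*\Psi-\cR_k^*P\Psi\|\to0$.
\end{Lemma}

\begin{proof}
Suppose first that $P\Psi=0$, and put $h_k=\Pi\cR_k^*\Psi$. Then $\|h_k\|^2=\langle\cR_kh_k,\Psi\rangle$. Passing to the limit in \eqref{CR} in the sense of distributions shows that any weak limit of $\cR_kh_k$ lies in $\cF_t$ for almost every $t$. Hence $\|h_k\|\to0$.

Suppose next that $P\Psi=\Psi$. By density we may take $\Psi=\vartheta(t)\cT_a\Omega_t$, with $\vartheta$ smooth and of small support. Replacing the cutoff in \eqref{rescale} by a smooth one changes $\cR_k^*\Psi$ by $o(1)$ and gives a smooth function $v_k$. By \eqref{CR} and Gaussian decay, each component of $\bar\partial_bv_k$ has the form $\sqrt\la\,\cR_k^*E_k$, where $\|E_k\|+\|\partial_tE_k\|\to0$.

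Its $L^2$ norm is $o(\la^{1/2})$. Since $\la\cR_k^*E_k=D\cR_k^*E_k-\cR_k^*D_tE_k$, its $H^{-1}$ norm is $o(\la^{-1/2})$. By interpolation, $\|\bar\partial_bv_k\|_{H^{-1/2}}\to0$. As $v_k$ tends weakly to zero, \eqref{kohn} gives $\|(1-\Pi)v_k\|\to0$.
\end{proof}

\subsection{Returns}
Suppose that $x$ has primitive period $L$. Near the origin, $\kappa_k^{-1}G^{jL}\kappa_k$ preserves $\alpha$ and commutes with $\partial_t$. Therefore, for all $t$ and small $z$,
\begin{equation}\label{return}
\begin{gathered}
\kappa_k(t+jL,z)=\kappa_k\big(t+s_{k,j}(z),\phi_{k,j}(z)\big),\\
ds_{k,j}=\tfrac12\omega(z,dz)-\tfrac12\omega(\phi_{k,j},d\phi_{k,j}).
\end{gathered}
\end{equation}
As $k\to\infty$ we have $s_{k,j}(0)\to0$, $\phi_{k,j}(0)\to0$ and $d\phi_{k,j}(0)\to S^j$. If $\sqrt\la\,\phi_{k,j}(0)\to a\in V$, then, locally uniformly,
\begin{equation}\label{returnlimit}
\begin{gathered}
\sqrt\la\,\phi_{k,j}(z/\sqrt\la)\to S^jz+a,\\
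\la\big(s_{k,j}(z/\sqrt\la)-s_{k,j}(0)\big)\to-\tfrac12\omega(a,S^jz).
\end{gathered}
\end{equation}
The first limit holds in $C^1$ by Taylor's formula. The second follows by integrating $ds_{k,j}$.

Put $\Phi(t)=\int_0^tb(G^sx)\,ds$.

\begin{Prop}[Scaling limits of quasimodes]\label{limit}
Let $u_k\in\cH$ have norm one and spectrum in $[\la_k-\delta_k,\la_k+\delta_k]$, where $\delta_k\to0$. Suppose that $\cR_ku_k\to F\not\equiv0$ locally uniformly. Then $x$ lies on a stable closed orbit, of primitive period $L$, say. After passing to a subsequence, there is an integer $N\ge1$ such that:
\begin{enumerate}
\item[(i)] $F(t)=e^{-i\Phi(t)}\cT_{z_0}U_tf_0$, where $f_0$ is an eigenvector of $\cM^N$;
\item[(ii)] $d(G^{T_k}x_k,x_k)=O(\la_k^{-1/2})$ for some $T_k\to NL$;
\item[(iii)] for all $T<NL$ and $R>0$, the map $\kappa_k$ is injective on $[0,T]\times B_{R/\sqrt\la}$ when $k$ is large. In particular $\|F\|_{L^2([0,NL]\times V)}\le1$.
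\end{enumerate}
\end{Prop}

\begin{proof}
\emph{The transport equation.} Pair \eqref{DA} with $\cR_k^*\Psi$, where $P\Psi=\Psi$. We have $(A-\la)u_k\to0$ and $A_{-1}u_k\to0$. The sequence $Zu_k$ is bounded and orthogonal to $\cH$, so its contribution tends to zero by Lemma~\ref{szego}. Using \eqref{intertwine} we obtain
\[
P_t\big(D_t+b(G^tx)\big)F=0 .
\]
Hence $F(t)=e^{-i\Phi(t)}U_tf$ for some $f\ne0$. In particular, $\|F(t)\|=\|f\|$ for all $t$.

\emph{The orbit closes up.} If $x$ is periodic, pass to a subsequence along which $\sqrt\la\,\phi_{k,j}(0)$ converges in $V\cup\{\infty\}$ for every $j\ge1$. Let $N$ be the least $j$ with a finite limit. If there is none, or if $x$ is not periodic, put $NL=\infty$.

We prove the injectivity in (iii). Suppose that two distinct points $(t,z/\sqrt\la)$ and $(t',z'/\sqrt\la)$ of the given set, with $t\ge t'$, have the same image for infinitely many $k$. Then
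\[
\kappa_k(t-t',z/\sqrt\la)=\kappa_k(0,z'/\sqrt\la).
\]
Any limit of $t-t'$ is either zero or a period $jL$ of $x$ with $1\le j<N$. The first case contradicts local injectivity. In the second, \eqref{return} gives $\phi_{k,j}(z/\sqrt\la)=z'/\sqrt\la$. Then $\phi_{k,j}(0)=O(\la^{-1/2})$, contrary to the choice of $N$.

Injectivity gives $T\|f\|^2\le1$ for all $T<NL$. So $NL$ is finite, and (iii) holds. Taking $T_k=NL-s_{k,N}(0)$ in \eqref{return} gives (ii).

\emph{The orbit is stable.} Let $a=\lim\sqrt\la\,\phi_{k,N}(0)$. Pass to a subsequence along which $e^{-i\la T_k}\to\zeta$. By \eqref{return} and \eqref{returnlimit},
\[
F(NL,z)=\zeta\,e^{-\frac i2\omega(a,S^Nz)}F(0,S^Nz+a)=\zeta\,(\cS^N\cT_{-a}f)(z).
\]
By \eqref{mono}, the left side equals $e^{-i\Phi(NL)}(\cS^N\cM^Nf)(z)$. Thus $f$ is an eigenvector of $\cT_a\cM^N$, and Lemma~\ref{affine} gives stability and (i).
\end{proof}

\section{Proofs of the $L^q$ estimates}\label{estimates}

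\subsection{Proof of Theorem~\ref{main}: the upper bound}
By \eqref{pointwise} and interpolation with $L^2$, the $\limsup$ in the theorem is finite. It is monotone in $\delta$. It therefore suffices to prove
\[
\limsup_k\la_k^{-\sigma(q)}\|u_k\|_{L^q}\le\Lambda_q
\]
for normalized $u_k$ with spectrum in $[\la_k-\delta_k,\la_k+\delta_k]$, $\delta_k\to0$. We may assume that the sequence on the left converges, and we pass to subsequences freely.

For $q=\infty$, center the coordinates at a maximum of $|u_k|$. Proposition~\ref{limit} and Lemma~\ref{iterate} give $|F(0,0)|\le\Lambda_\infty$, as required.

Let $q<\infty$, fix $\ep>0$, and put $E_k=\{|u_k|\ge\ep\la^{n/2}\}$. Then
\begin{equation}\label{small}
\la^{-q\sigma(q)}\int_{X\setminus E_k}|u_k|^q\,d\mu\le\ep^{q-2}.
\end{equation}
If $E_k$ is nonempty along a subsequence, choose $x_k^1\in E_k$ and apply Proposition~\ref{limit}. This gives a limit $F^1$, times $T^1_k\to T^1=N_1L_1$, and arcs $\Gamma_k^1=\{G^tx_k^1:0\le t\le T_k^1\}$.

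Suppose that $\Gamma^1_k,\dots,\Gamma^{i-1}_k$ have been chosen. If $E_k$ lies within $O(\la^{-1/2})$ of their union, stop. Otherwise choose $x_k^i\in E_k$ whose distance to the union, multiplied by $\sqrt\la$, tends to infinity, and repeat.

By (ii), $G^t\Gamma_k^j$ lies within $O(\la^{-1/2})$ of $\Gamma_k^j$ for bounded $t$. It follows that $\sqrt\la\,d(\Gamma_k^i,\Gamma_k^j)\to\infty$ for $j<i$. Together with (iii), this shows that the masses
\[
m_i=\|F^i\|^2_{L^2([0,T^i]\times V)}
\]
satisfy $\sum_im_i\le1$. Since $|F^i(0,0)|\ge\ep$, inequality \eqref{carlen} gives $m_i\ge(2\pi)^n\ep^2L_{\min}$, where $L_{\min}>0$ is a lower bound for all periods. So the process stops after finitely many steps.

Hence there is $R$ such that, for every $\eta>0$ and all large $k$, the sets $\kappa_k^i([-\eta,T^i+\eta]\times B_{R/\sqrt\la})$ cover $E_k$. Local uniform convergence and Lemma~\ref{iterate} give
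\[
\limsup_k\la^{-q\sigma(q)}\int_{E_k}|u_k|^q\,d\mu\le\sum_i\|F^i\|^q_{L^q([0,T^i]\times V)}\le\Lambda_q^q\sum_im_i^{q/2}\le\Lambda_q^q .
\]
Add \eqref{small} and let $\ep\to0$.

\subsection{Proof of Theorem~\ref{main}: the lower bound}\label{lower}
Let $\gamma$ be stable, take $x_k=x\in\gamma$, and let $f$ be an eigenvector of $\cM$ with $L\|f\|^2=1$. Put $F(t)=e^{-i\Phi(t)}U_tf$. By \eqref{mono}, $F(t+L)=e^{i\theta}\cS F(t)$ for some real $\theta$. Choose $\la_k=(2\pi k-\theta)/L$.

In this case $s_{k,j}(0)=0$ and $\phi_{k,j}(0)=0$. Summing over preimages and using \eqref{returnlimit}, we find
\begin{equation}\label{periodize}
\langle\cR_k^*\Psi,\cR_k^*\Psi'\rangle\to\Big\langle\sum_{j\in\Z}e^{-ij\theta}\cS^{-j}\Psi(\cdot+jL),\Psi'\Big\rangle
\end{equation}
for $\Psi,\Psi'\in C_c(\R\times V)$. By density this extends to all $L^2$ functions with bounded support in $t$.

Choose $\vartheta\in C_c^\infty(\R)$ with $\sum_j\vartheta(t+jL)=1$, and put $v_k=\cR_k^*(\vartheta F)$. The sum in \eqref{periodize} equals $F$ for $\Psi=\vartheta F$, and it equals $0$ for $\Psi=\vartheta'F$. Therefore
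\[
\|v_k\|\to1,\qquad\cR_kv_k\rightharpoonup F,\qquad\|\cR_k^*(\vartheta'F)\|\to0 .
\]
By \eqref{intertwine},
\[
(D+b-\la)v_k=\cR_k^*\big(\vartheta\,(D_t+b(G^tx))F\big)+o(1).
\]
The function in parentheses is annihilated by $P$. Lemma~\ref{szego} gives $\Pi(D+b-\la)v_k\to0$, and also $(1-\Pi)v_k\to0$. Hence
\[
(A-\la)\Pi v_k=\Pi(D+b-\la)v_k-Z^*(1-\Pi)v_k+A_{-1}\Pi v_k\to0 .
\]

If $\delta_k\to0$ slowly enough, then $u_k=\Pi_{[\la_k-\delta_k,\la_k+\delta_k]}v_k=v_k+o(1)$ in $L^2$. By Lemma~\ref{compact}, $\cR_ku_k\to F$ locally uniformly. Since $\kappa_k$ is injective on $[0,T]\times B_{R/\sqrt\la}$ for $T<L$ and large $k$,
\[
\liminf_k\la_k^{-\sigma(q)}\|u_k\|_{L^q}\ge\|F\|_{L^q([0,L]\times V)} .
\]
Taking the supremum over $f$ and $\gamma$ completes the proof. \qed

\subsection{Proof of Corollary~\ref{pq}}
(a) Split the multiplier at $|A-\la|=R\delta$. By Theorem~\ref{main}, the inner part contributes at most $\|\chi\|_\infty\Lambda_q$ to the limit. Summing over unit windows, the outer part has norm at most
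\[
C\la^{\sigma(q)}\sup_{|s|>R}(1+|s|)^{n+2}|\chi(s)|,
\]
uniformly in $\delta\le1$. Let $R\to\infty$. For the lower bound, choose $s_0$ with $|\chi(s_0)|=\|\chi\|_\infty>0$ and take $\la=\la_k-\delta s_0$. The function $u_k$ of Section~\ref{lower} is then the image of a function whose norm tends to $\|\chi\|_\infty^{-1}$.

(b) If there is no stable orbit, use $\|\Pi_I\|_{L^p\to L^q}\le\|\Pi_I\|_{L^2\to L^{p'}}\|\Pi_I\|_{L^2\to L^q}$. If $\gamma$ is stable, take $u_k$ as in Section~\ref{lower}, and let $w_k$ be its restriction to the $\la^{-1/2}$-neighborhood of $\gamma$. For a window $I$ containing the spectrum of $u_k$,
\[
\langle\Pi_Iw_k,w_k\rangle\ge|\langle w_k,u_k\rangle|^2/\|u_k\|^2\gtrsim1 .
\]
H\"older's inequality gives $\|w_k\|_{L^p}\|w_k\|_{L^{q'}}\le C\la^{-n(1/p-1/q)}$, and the claim follows. \qed

\section{Laplace eigenfunctions in the complex and real domains}\label{laplace}

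From now on $A=W\sqrt{-\Delta}\,W^*$.

\subsection{Proof of Theorem~\ref{husimi}}
For an eigenfunction $\vp$ we have $\cP\vp=\la^{-n/4}QW\vp$, where
\[
Q=W(\cP^*\cP)^{1/2}(-\Delta)^{n/8}W^*.
\]
This is a Toeplitz operator of order zero, whose symbol is a positive function $w\in C^\infty(X)$. Since $Q-w\Pi$ is compact,
\begin{equation}\label{weight}
\tilde\vp_k=a_kQW\vp_k=a_k\,w\,W\vp_k+o_{L^2}(1),\qquad a_k\asymp1 .
\end{equation}
The sequence $\tilde\vp_k$ is admissible, because $(A-\la_k)QW\vp_k=[A,Q]W\vp_k$ and $[A,Q]$ has order zero.

For a normalized admissible sequence, $\|u_k\|_{L^q}\le\|u_k\|_{L^\infty}^{1-2/q}$. Conversely, Lemma~\ref{compact} shows that $\|u_k\|_{L^\infty}\gtrsim\la^{n/2}$ implies $\|u_k\|_{L^q}\gtrsim\la^{\sigma(q)}$. This proves the first assertion.

By \eqref{weight}, along a subsequence, the scaling limit of $\tilde\vp_k$ is a positive multiple of $w(G^tx)F(t,z)$, where $F$ is the scaling limit of $W\vp_k$. In particular,
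\begin{equation}\label{same}
\|\tilde\vp_k\|_{L^\infty}=o(\la_k^{n/2})\iff\|W\vp_k\|_{L^\infty}=o(\la_k^{n/2}).
\end{equation}
Proposition~\ref{limit} and the description of $\cM$ in Section~\ref{fock} give (b) and the first part of (a). Finally, a fixed amount of the mass of $\tilde\vp_k$ lies in tubes that shrink to an arc of $\gamma$. So every weak$^*$ limit charges $\gamma$. \qed

\subsection{Proof of Theorem~\ref{real}}
Let $\pi\colon X\to M$ be the projection. We regard functions on $M$ as functions on $X$. For $y\in C^\infty(M)$, the operator $WyW^*-\Pi y\Pi$ has order $-1$ and $[y,\Pi]$ has order $-\frac12$. Therefore
\begin{equation}\label{comm}
\|(Wy-yW)\vp\|\le C\|\vp\|_{H^{-1/2}} .
\end{equation}
By the closed graph theorem, $C$ is uniform for $y$ in bounded subsets of $C^\infty(M)$.

\begin{Lemma}\label{local}
Let $\psi\in C_c^\infty(\R^m)$, and let $y$ range over a bounded subset of $C^\infty(M;\R^m)$. For $K\ge1$ put $\psi_K=\psi(\sqrt\la\,y/K)$. If $\vp$ is normalized with spectrum in $[\la-1,\la+1]$, then
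\[
\|W(\psi_K\vp)-\psi_KW\vp\|\le C/K .
\]
\end{Lemma}

\begin{proof}
For $\xi\in\R^m$ put $h=\sqrt\la\,\xi\cdot y/K$, and let $0\le s\le1$. Since $\vp=-\la^{-2}\Delta\vp+O_{L^2}(\la^{-1})$, integration by parts gives, for any test function $\phi$,
\[
|\langle e^{ish}\vp,\phi\rangle|\le C\la^{-1}\big(\|\nabla\phi\|+\sqrt\la\,\langle\xi\rangle\|\phi\|\big).
\]
Use this for the part of $\phi$ with frequencies below $\la$, and the Cauchy--Schwarz inequality for the rest. This gives $\|e^{ish}\vp\|_{H^{-1/2}}\le C\la^{-1/2}\langle\xi\rangle$. By \eqref{comm} and the identity
\[
We^{ih}-e^{ih}W=i\int_0^1e^{i(1-s)h}(Wh-hW)e^{ish}\,ds,
\]
we get $\|(We^{ih}-e^{ih}W)\vp\|\le C\langle\xi\rangle^2/K$. Integrate against $\hat\psi(\xi)$.
\end{proof}

Below, $\gamma$ ranges over geodesic segments of a fixed small length, and $\gamma'$ is the concentric segment of twice that length. Write $\cN_K(\gamma)$ for the $K\la^{-1/2}$-neighborhood of $\gamma$ in $M$.

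\begin{Prop}\label{equiv}
Let $\vp_k$ be normalized with spectrum in $[\la_k-1,\la_k+1]$, $\la_k\to\infty$, and let $2<p<p_c$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\|W\vp_k\|_{L^\infty(X)}=o(\la_k^{n/2})$;
\item[(ii)] $\sup_\gamma\|\vp_k\|_{L^2(\cN_K(\gamma))}\to0$ for every $K$;
\item[(iii)] $\|\vp_k\|_{L^p(M)}=o(\la_k^{\sigma(p)/2})$.
\end{enumerate}
\end{Prop}

\begin{proof}
H\"older's inequality shows that (iii) implies (ii). For $\frac{2(m+2)}m<p<p_c$, Blair and Sogge \cite[Theorem~1.1]{BS} prove
\[
\|\vp_k\|_{L^p}\le C\la_k^{\sigma(p)/2}\sup_\gamma\|\vp_k\|_{L^2(\cN_1(\gamma))}^{p_c/p-1}.
\]
With interpolation against $L^2$ for smaller $p$, this shows that (ii) implies (iii).

To compare (i) and (ii), let $y=(y',y_m)$. Here $y'$ consists of the normal Fermi coordinates along $\gamma'$, cut off outside a neighborhood of $\gamma'$. The function $y_m\ge0$ vanishes near $\gamma$ and equals one outside a slightly larger neighborhood of $\gamma$. We can arrange that $c\,d(\cdot,\gamma')\le|y|\le C\,d(\cdot,\gamma)$, with $y$ bounded in $C^\infty$ uniformly in $\gamma$. Put $u_k=W\vp_k$. Since $W$ is unitary, Lemma~\ref{local} gives
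\begin{align}
\|u_k\|_{L^2(\pi^{-1}\cN_K(\gamma))}&\le\|\vp_k\|_{L^2(\cN_{CK}(\gamma'))}+C/K,\label{down}\\
\|\vp_k\|_{L^2(\cN_K(\gamma))}&\le\|u_k\|_{L^2(\pi^{-1}\cN_{CK}(\gamma'))}+C/K.\label{up}
\end{align}

If (i) fails, Lemma~\ref{compact} shows that, along a subsequence, $u_k$ has a fixed amount of mass over $\cN_C(\gamma_k)$ for some segments $\gamma_k$. Then \eqref{down}, with $K$ large, contradicts (ii).

Assume (i). Split $\pi^{-1}\cN_{CK}(\gamma')$ into the set $E_1$ where the transverse velocity satisfies $|\dot y'|\le K^2\la^{-1/2}$, and its complement $E_2$. Since $\mu(E_1)\le C_K\la^{-n}$, the mass of $u_k$ on $E_1$ tends to zero.

Along geodesics, $|\ddot y'|\le C(|y'|+|\dot y'|)$. So an orbit starting in $E_2$, with $K$ large, satisfies $\dot y'(t)\cdot\dot y'(0)\ge\frac12|\dot y'(0)|^2$ for $|t|\le t_0$, where $t_0>0$ is fixed. Every orbit segment of length $t_0$ therefore spends time at most $C/K$ in $E_2$. By invariance of $\mu$ and Sobolev embedding in $t$,
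\begin{align*}
\int_{E_2}|u_k|^2d\mu&=\frac1{t_0}\int_X\int_0^{t_0}(\mathbf 1_{E_2}|u_k|^2)(G^tx)\,dt\,d\mu\\
&\le\frac CK\big(\|u_k\|^2+\|(D-\la)u_k\|^2\big)\le\frac {C'}K .
\end{align*}
By \eqref{up}, the upper limit in (ii) is at most $CK^{-1/2}$ for all large $K$. It is nondecreasing in $K$, so it is zero.
\end{proof}

Theorem~\ref{real} follows from Proposition~\ref{equiv} and the case $q=\infty$ of Theorem~\ref{main}. Together with \eqref{same}, the proposition also proves the equivalences stated before Theorem~\ref{exact}.

\section{Exact eigenfunctions as extremals}\label{modes}

\subsection{Proof of Theorem~\ref{exact}(a),(b): generic metrics}
Fix a large integer $N_0=N_0(m)$. Call a closed geodesic $\gamma$ \emph{elliptic} if the eigenvalues of $S$ are $e^{\pm i\theta_j}$, with $\beta\cdot\theta\notin2\pi\Z$ for all $\beta\in\Z^n$ such that $0<|\beta|\le N_0$. An elliptic geodesic persists, and stays elliptic, under small changes of the metric.

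For suitable determinations of the $\theta_j$, the Gaussian beam construction \cite{BB,Ral} gives real numbers
\begin{equation}\label{quasi}
\begin{gathered}
\nu_k=\frac{2\pi k+\frac12\sum_j\theta_j}L+\sum_{i=1}^{2m+2}c_ik^{-i/2},\\
\operatorname{dist}(\nu_k,\operatorname{spec}\sqrt{-\Delta})\le Ck^{-m-1}.
\end{gathered}
\end{equation}
The $c_i$ are found by solving finitely many linear periodic differential equations along $\gamma$. Their solvability uses only finitely many nonresonance conditions, and this determines $N_0$. Consequently, in a smooth compact family of metrics with elliptic geodesics, the $c_i$ are smooth and $C$ is uniform.

\begin{Lemma}\label{slow}
Let $\gamma$ be elliptic for $g$, and let $f\ge0$ be smooth and vanish on $\gamma$. Put $g_s=e^{sf}g$, and choose $s_0$ so that $\gamma$ is elliptic for $|s|\le s_0$. Set
\[
C_0=1+\frac1{2L}\sum_j\sup_s|\dot\theta_j(s)| .
\]
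Then, for every $N$, each interval $I\subset[-s_0,s_0]$ of positive length contains an $s$ with the following property. The metric $g_s$ has a frequency $\la>N$, all of whose normalized eigenfunctions satisfy
\begin{equation}\label{moment}
\la\int_Mf|\vp|^2\,dV_{g_s}<2C_0+3 .
\end{equation}
\end{Lemma}

\begin{proof}
The curve $\gamma$ is a geodesic of the same length for every $g_s$. So \eqref{quasi} gives $|\dot\nu_k(s)|\le C_0$ for large $k$.

The frequencies of $g_s$ form analytic branches $\la_j(s)$. Outside a countable set of $s$, branches that meet coincide identically. For such $s$, differentiating the Rayleigh quotient gives, for every normalized $\vp$ in the eigenspace,
\[
\dot\la_j=-\frac{\la_j}2\int_Mf|\vp|^2\,dV_{g_s}+O(\la_j^{-1}).
\]

Suppose that the conclusion fails on $I$, and take $k$ large. Whenever $|\la_j-\nu_k|\le1$ and $s$ is outside the countable set, we then have $\dot\la_j\le-C_0-1$. Thus $\la_j-\nu_k$ decreases at speed at least one while it lies in $[-1,1]$. The set
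\[
\{s\in I:|\la_j(s)-\nu_k(s)|\le Ck^{-m-1}\}
\]
therefore has measure at most $2Ck^{-m-1}$. By Weyl's law and the bound $|\dot\la_j|\le C\la_j$, only $O(k^m)$ of these sets are nonempty. By \eqref{quasi} they cover $I$. Hence $|I|=O(k^{-1})$, a contradiction.
\end{proof}

We next show that \eqref{moment} forces maximal growth. Let $B$ be the union of the balls of radius $r$ about the finitely many self-intersections of $\gamma$. Semiclassical measures are flow invariant, so any sequence of eigenfunctions has mass at most $Cr+o(1)$ in $B$, with $C$ locally uniform in the metric. Fix $r$ with $Cr<\frac12$, and suppose that
\begin{equation}\label{quadratic}
f\ge c\,d(\cdot,\gamma)^2\quad\text{outside }B.
\end{equation}
If \eqref{moment} holds along a sequence $\la\to\infty$, Chebyshev's inequality puts mass at least $\frac14$ within $K\la^{-1/2}$ of $\gamma$, for some fixed $K$. By Proposition~\ref{equiv}, the metric has maximal growth.

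\emph{Proof of (a).} The ideal sheaf of the analytic curve $\gamma$ is coherent. By Cartan's Theorem~A \cite{Cartan}, it is generated by finitely many global analytic functions. Let $f$ be the sum of their squares. It satisfies \eqref{quadratic}.

Let $O_N$ be the set of $s$ with the property in Lemma~\ref{slow}. It is dense by that lemma. It is open, because under perturbation of the metric the frequency $\la$ persists nearby, and the nearby eigenfunctions accumulate only in its eigenspace. Every $s\in\bigcap_NO_N$ gives a metric of maximal growth.

\emph{Proof of (b).} Let $\mathcal E$ be the open set of smooth metrics with an elliptic closed geodesic. Fix $g_0\in\mathcal E$. For $g$ near $g_0$, let $\gamma_g$ be the continuation of its elliptic geodesic. Define $B$ using $\gamma_{g_0}$, and put
\[
f_g=\eta\cdot\rho\big(d_{g_0}(\cdot,\gamma_g)^2\big).
\]
Here $\eta\ge0$ is smooth, vanishes near the self-intersections of $\gamma_{g_0}$, and equals one outside $B$. The smooth nondecreasing function $\rho$ is the identity near $0$ and is constant beyond a small threshold.

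On a small neighborhood $\mathcal U$ of $g_0$, the function $f_g$ is smooth, depends continuously on $g$, and satisfies \eqref{quadratic}. It does not change along the family $e^{sf_g}g$. We may use one constant $C_0$ for all $g\in\mathcal U$.

Consider the metrics in $\mathcal U$ that have a frequency $\la>N$ whose whole eigenspace satisfies \eqref{moment} with $f=f_g$. As in (a), they form an open dense subset of $\mathcal U$. Countably many such neighborhoods cover $\mathcal E$. So the metrics in $\mathcal E$ without maximal growth form a meagre set.

Finally, we use the theorem of Klingenberg and Takens \cite{KT} (see also \cite{Ano}). Given an open, dense, conjugation invariant set of symplectic matrices, a generic metric has all its linear Poincar\'e maps in that set. We exclude the proper algebraic subset defined by the resonances of order at most $N_0$. Then every stable closed geodesic of a generic metric is elliptic. With Theorem~\ref{real}, this proves (b). \qed

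\subsection{Proof of Theorem~\ref{exact}(c): a torus of revolution}
On $(\R/2\pi\Z)\times(\R/\ell\Z)$, with $\ell$ to be chosen, take
\[
g=a(y_1)(dy_1^2+dy_2^2),\qquad a(y_1)=2-\sin^4(y_1/2).
\]
Let $c=\xi_2$ be the Clairaut integral on $S^*M$. For $1<c<\sqrt2$ the coordinate $y_1$ oscillates. During one oscillation $y_2$ advances by
\[
\Theta(c)=-I'(c),\qquad I(c)=2\int(a-c^2)_+^{1/2}\,dy_1 .
\]
The return map is $(y_2,c)\mapsto(y_2+\Theta(c),c)$. The function $\Theta$ is positive and analytic. It tends to infinity as $c\to1$, which is the separatrix. It also does so as $c\to\sqrt2$, because the maximum of $a$ is quartic. Choose $\ell=\min\Theta$. The geodesics at a minimum point of $\Theta$ are closed with $S=I$, so they are stable.

Every stable closed geodesic has $1<|c|<\sqrt2$. Indeed, the circle $y_1=\pi$ is hyperbolic, and the curvature vanishes along the circle $y_1=0$. For $|c|<1$ the advance $\int_0^{2\pi}c(a-c^2)^{-1/2}dy_1$ has positive derivative, so $S$ is a nontrivial shear.

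Suppose that $g$ has maximal growth. Then there are normalized eigenfunctions $u_k$ of $A$, and points $x_k\to x$, with $|u_k(x_k)|\ge\ep\sqrt\la$. By Proposition~\ref{limit}, $x$ lies on a stable closed geodesic. Put $h=1/\la$, $c_k=c(x_k)$ and $c_*=c(x)$. By symmetry we may assume $c_*\in(1,\sqrt2)$. Closedness gives $\Theta(c_*)\in(\ell/j)\Z$ for some integer $j\ge1$. Part (ii) of the proposition, read in the return map, gives
\begin{equation}\label{twist}
\Theta(c_k)-\Theta(c_*)=O(\sqrt h).
\end{equation}

The translations in $y_2$ act on $X$ and commute with $W$. Their generator $Y$ satisfies $\alpha(Y)=c$. Decompose $u_k=\sum_\eta u_{k,\eta}$, where $Yu_{k,\eta}=i\eta u_{k,\eta}$ and $\eta\in(2\pi/\ell)\Z$. Each term is an eigenfunction of $A$ with eigenvalue $\la$. We show in three steps that the sum is too small at $x_k$.

\emph{Distant modes.} Apply the second bound of \eqref{pointwise} at $x_k$ to the eigenfunction
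\[
\sum_{|\eta-\la c_k|>K\sqrt\la}(\eta-\la c_k)^{-1}u_{k,\eta},
\]
whose norm is at most $(K\sqrt\la)^{-1}$. It follows that the modes with $|\eta-\la c_k|>K\sqrt\la$ contribute at most $C\sqrt\la/K$ to $u_k(x_k)$. The constant is uniform over all eigenfunctions, so we may fix $K$ with $C/K<\ep/2$.

\emph{Single modes.} The function $|u_{k,\eta}|$ is invariant under $Y$, and $Y$ is not parallel to $\Xi$ at $x$. If $F$ is a scaling limit of a sequence $u_{k,\eta_k}$, then $|F(0,\cdot)|$ is constant on a line through the origin. Since $F(0)\in\cF_0$, this forces $F(0,0)=0$. Hence $\sup_\eta|u_{k,\eta}(x_k)|=o(\sqrt\la)$.

\emph{The number of remaining modes is bounded.} If $u_{k,\eta}\ne0$ and $c=h\eta$, then $-c^2$ is an eigenvalue of $-h^2\partial_{y_1}^2-a$. For $c$ near $c_*$, the energy curve is regular and connected. As $\Theta$ is analytic and nonconstant, there is $r\ge2$ with $I^{(r)}(c_*)\ne0$. The Bohr--Sommerfeld rule to all orders \cite{CdV2} gives smooth functions $I_i$ such that
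\[
I(c)+\sum_{i=2}^rh^iI_i(c)\in2\pi h\big(\Z+\tfrac12\big)+O(h^{r+1}).
\]
Let $R_h(c)$ be the left side plus $\Theta(c_*)c$. Since $c\in(2\pi h/\ell)\Z$, we get
\[
R_h(c)\in(\pi h/j)\Z+O(h^{r+1}).
\]
On the interval $|c-c_k|\le K\sqrt h$, estimate \eqref{twist} gives $R_h'=O(\sqrt h)$. So $R_h$ varies by $O(h)$ there, and only boundedly many points of $(\pi h/j)\Z$ can occur.

Each such point accounts for at most $r$ values of $c$. Otherwise there would be $r+1$ values, at mutual distance at least $2\pi h/\ell$, on which $R_h$ agrees up to $O(h^{r+1})$. Their $r$-th divided difference would be $O(h)$. This is impossible, because $R_h^{(r)}\to I^{(r)}(c_*)\ne0$ uniformly on the interval.

The three steps give $|u_k(x_k)|\le(\ep/2+o(1))\sqrt\la$, a contradiction. \qed

\end{document}
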